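# The least singular value under two moments: universality down to exponentially small scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an $n\times n$ matrix with i.i.d. real entries of mean zero and variance one. With no further assumption, we prove that
$$\mathbb P\big(\|A^{-1}\|\ge \sqrt n/\varepsilon\big)=(1+o(1))\big(1-e^{-\varepsilon-\varepsilon^2/2}\big)+O(e^{-cn})$$
uniformly in $\varepsilon>0$. The relative error is polynomially small as soon as a moment of order greater than two is finite. The theorem extends to non-identically distributed entries under Lindeberg's condition and a uniform nondegeneracy assumption.

## 1. Introduction

Let $s_1(A)\ge\dots\ge s_n(A)=1/\|A^{-1}\|$ be the singular values of a random $n\times n$ real matrix $A$. Put
$$p_A(\varepsilon)=\mathbb P\big(s_n(A)\le\varepsilon n^{-1/2}\big),\qquad F(\varepsilon)=1-e^{-\varepsilon-\varepsilon^2/2}.$$
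The function $F$ is 1-Lipschitz, $F'(0)=1$, and $\frac34\min(\varepsilon,1)\le F(\varepsilon)\le\min(\varepsilon,1)$. Edelman [E] proved that $p_{G_n}(\varepsilon)\to F(\varepsilon)$ for the standard Gaussian matrix $G_n$.

### Previous results

Suppose the entries are i.i.d. with mean zero and variance one.

* For subgaussian entries, Rudelson [R] proved that $\|A^{-1}\|\le Cn^{3/2}/\varepsilon$ with probability at least $1-\varepsilon$, when $\varepsilon>C/\sqrt n$.
* Rudelson and Vershynin [RV1] improved this to $p_A(\varepsilon)\le C\varepsilon+Ce^{-cn}$. Rebrova and Tikhomirov [RT] removed the subgaussian assumption. Livshyts [L] and Livshyts, Tikhomirov and Vershynin [LTV] removed identical distribution. The constant in front of $\varepsilon$ is unspecified in all these results.
* Tao and Vu [TV] proved $p_A(\varepsilon)=F(\varepsilon)+O(n^{-c})$ when a sufficiently high moment is finite. See [W] for a quantitative version with light tails.
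* For subgaussian entries, Sah, Sahasrabudhe and Sawhney [SSS] proved
$$p_A(\varepsilon)=\big(1+O((\log n)^{-1/16})\big)p_{G_n}(\varepsilon)+O(e^{-cn}).$$
Häggblom [H] gave a version with a deterministic preconditioner, for symmetric subgaussian entries.
* For uniform $\pm1$ entries, He and Cheng [HC] proved the Spielman–Teng conjecture $p_A(\varepsilon)\le\varepsilon+e^{-cn}$. Gong [G] obtained it with the optimal exponential rate.

### New results

Fix $\kappa\in(0,1/2]$. Call a real random variable $\xi$ *admissible* if
$$\mathbb E\xi=0,\qquad \mathbb E\xi^2=1,\qquad \mathbb E|\xi|\ge\kappa .$$
Every variable of mean zero and variance one is admissible for some $\kappa$, and the standard Gaussian is admissible for every $\kappa$. A vector or matrix is admissible if its entries are independent and admissible. Define
$$\delta_n(\xi)=\mathbb E\Big[\xi^2\min\Big(1,\frac{|\xi|}{\sqrt n}\Big)\Big],\qquad \delta(A)=\frac1{n^2}\sum_{i,j}\delta_n(A_{ij}).$$
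The condition $\delta(A)\to0$ is equivalent to Lindeberg's condition: $n^{-2}\sum_{i,j}\mathbb E[A_{ij}^2\mathbf 1_{|A_{ij}|>t\sqrt n}]\to0$ for every $t>0$.

**Theorem 1.** There are $C,c>0$, depending only on $\kappa$, such that for every admissible $n\times n$ matrix $A$ and every $\varepsilon\ge0$,
$$|p_A(\varepsilon)-F(\varepsilon)|\le C\,\delta(A)^{1/100}\min(\varepsilon,1)+Ce^{-cn}.$$

For a fixed $\xi$, dominated convergence gives $\delta_n(\xi)\to0$. Also $\delta_n(\xi)\le n^{-\alpha/2}\mathbb E|\xi|^{2+\alpha}$ for $0<\alpha\le1$. This gives the following.

**Corollary 2.** Let the entries of $A$ be i.i.d. copies of any $\xi$ with mean zero and variance one. Then, uniformly in $\varepsilon\ge0$,
$$p_A(\varepsilon)=(1+o(1))F(\varepsilon)+O(e^{-cn}),\qquad\text{so}\qquad p_A(\varepsilon)\le(1+o(1))\varepsilon+Ce^{-cn}.$$
If $\mathbb E|\xi|^{2+\alpha}<\infty$ for some $0<\alpha\le1$, the $o(1)$ is $O(n^{-\alpha/200})$.

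This reduces the moment hypotheses of [TV] and [SSS] to finite variance and replaces the constant of [RT] by the sharp one. In the subgaussian class of [R] and [SSS], it improves the relative error from $(\log n)^{-1/16}$ to $n^{-1/200}$. To my knowledge, even convergence at a fixed $\varepsilon$ is new under finite variance. For sign matrices, the upper bounds of [HC, G] remain sharper. The exponent $1/100$ is not optimized.

The method also gives joint convergence.

**Theorem 3.** Let $A_n$ be admissible $n\times n$ matrices, with $\kappa$ fixed and $\delta(A_n)\to0$. For each fixed $m$, the vector $\sqrt n\,(s_n(A_n),\dots,s_{n-m+1}(A_n))$ has the same limit in distribution as for $G_n$.

In Corollary 2, the $o(1)$ cannot be removed or given a universal rate.

**Proposition 4.** For every positive sequence $r_n\to0$ there is a $\xi$ of mean zero and variance one with the following property. For infinitely many $n$, the matrix with i.i.d. entries $\xi$ satisfies $p_A(\varepsilon)\ge(1+r_n)\varepsilon$ for some $\varepsilon\ge1/n$.

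### Method

Following [TV], we sample $k$ columns of $A^{-1}$ and reduce to a $k\times k$ matrix. To make the sampling error proportional to $\varepsilon$, we show that the columns of $A^{-1}$ have comparable lengths even on the rare event that $A^{-1}$ is very large (Section 4). We then replace $k$ rows by Gaussian rows, using a local limit theorem (Section 6). The idea of combining the rank-one secular equation with Gaussian replacement at exponentially small scales is from [SSS].

## 2. Conventions and quoted tools

Constants $C,c>0$ depend only on $\kappa$ and may change from line to line. Numbered constants are fixed. We may assume that $n$ is large. We write $|x|$ for the Euclidean norm, $g$ for a standard Gaussian vector, and $\mathbb E[Z;B]=\mathbb E Z\mathbf 1_B$.

**We may assume that all entries have densities.** Indeed, $(A+uG_n)/\sqrt{1+u^2}$ is admissible with parameter $\kappa/2$ for $u\le1$. As $u\to0$, its singular values and its $\delta$ converge to those of $A$. Theorem 1 passes to the limit at continuity points of $p_A$, and then everywhere by right continuity. For Theorem 3, let $u=u_n\to0$ sufficiently fast. From now on, all submatrices have full rank almost surely.

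For admissible $\xi$ let $\bar\xi=\xi-\xi'$, where $\xi'$ is an independent copy. Since $\mathbb E|\bar\xi|\ge\kappa$ and $\mathbb E\bar\xi^2=2$, the Paley–Zygmund and Chebyshev inequalities give
$$\mathbb P(\kappa/2\le|\bar\xi|\le6/\kappa)\ge\kappa^2/16. \tag{2.1}$$
Since $\mathbb E[\xi^2;|\xi|\ge1/2]\ge3/4$, we also have
$$\delta_n(\xi)\ge 3/(8\sqrt n). \tag{2.2}$$

We use Esseen's inequality [Es]: for a finite positive measure $\mu$ on $\mathbb R^d$, $d\le2$,
$$\mu\{x:|x-z|\le s\}\le Cs^d\int_{|\theta|\le1/s}|\widehat\mu(\theta)|\,d\theta. \tag{2.3}$$

Besides Edelman's limit, Theorem 1 uses only one result about random matrices.

**Livshyts's lemma** ([L, Lemma 5.3]; see [LTV, Lemma 2.1]). Let $B$ be an $n\times n$ matrix with independent entries. Suppose $\mathbb E\|B\|_{\rm HS}^2\le Kn^2$ and $\sup_x\mathbb P(|B_{ij}-x|<1)\le b<1$ for all $i,j$. There are $\alpha,c>0$, depending only on $K,b$, such that the following holds with probability at least $1-2e^{-cn}$. Every unit vector $x$ within distance $\alpha$ of a vector with at most $\alpha n$ nonzero coordinates satisfies $|Bx|>c\sqrt n$.

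Such vectors $x$ are called compressible.

**Lemma 2.1.** Let $M$ be an admissible $(n-d)\times n$ matrix, $d\in\{0,1,2\}$. With probability at least $1-Ce^{-cn}$, every $x$ with $|Mx|\le c_1\sqrt n\,|x|$ has at least $c_1n$ coordinates satisfying
$$c_1|x|/\sqrt n\le|x_j|\le|x|/(c_1\sqrt n).$$

*Proof.* Append $d$ Gaussian rows to $M$. By (2.1), Livshyts's lemma applies to the resulting matrix multiplied by $4/\kappa$. For a unit vector $x$ determined by $M$, the new rows map $x$ to a vector of length at most 2 with probability at least $1/2$. Hence, with probability at least $1-Ce^{-cn}$, we have $|Mx|>c\sqrt n$ for all compressible $x$.

Let $x$ be a unit vector that is not compressible. At most $\alpha n$ of its coordinates exceed $(\alpha n)^{-1/2}$ in modulus, so the others carry squared norm at least $\alpha^2$. Those below $\alpha/(2\sqrt n)$ carry at most $\alpha^2/4$. So at least $3\alpha^3n/4$ coordinates lie between the two thresholds. ∎

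## 3. Fourier decay on the kernel

For an admissible vector $X\in\mathbb R^n$ put
$$\Psi_X(\theta)=\sum_j\mathbb E\sin^2(\theta_j\bar X_j/2).$$
We have $|\mathbb Ee^{isX_j}|^2=1-2\mathbb E\sin^2(s\bar X_j/2)$, so
$$|\mathbb Ee^{i\langle\theta,X\rangle}|\le e^{-\Psi_X(\theta)}. \tag{3.1}$$
By Minkowski's inequality, $\sqrt{\Psi_X}$ is 1-Lipschitz. In particular,
$$\Psi_X(\theta+\zeta)\ge\tfrac12\Psi_X(\theta)-|\zeta|^2. \tag{3.2}$$

The next lemma is a version of the randomized least common denominator estimate of [LTV]. We also need codimension two, so we give a proof. It is a continuous form of the counting arguments in [T, LTV], with column weights as in [RT, L].

**Lemma 3.1.** There are $a,\gamma\in(0,1)$, depending only on $\kappa$, with the following property. Let $M$ be an admissible $(n-d)\times n$ matrix, $d\in\{1,2\}$, and let $X$ be an admissible vector. With probability at least $1-Ce^{-cn}$,
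$$\Psi_X(\theta)\ge\min(a|\theta|^2,\gamma n)\quad\text{for all }\theta\in\ker M\text{ with }|\theta|\le e^{\gamma n/2}. \tag{3.3}$$

*Proof.* We choose $\gamma$ at the end. The other constants do not depend on it. Let $\Psi$ be the minimum of $\Psi_X$ and the functions $\Psi_Z$, where $Z$ runs over the rows of $M$. Then $\Psi$ is deterministic and $\sqrt\Psi$ is 1-Lipschitz.

Put $b=c_1\kappa/3$. On the event of Lemma 2.1, (2.1) gives a constant $a\in(0,1)$ such that
$$\Psi(\theta)\ge a|\theta|^2\qquad(\theta\in\ker M,\ |\theta|\le b\sqrt n).$$
Suppose that this event holds and (3.3) fails. Choose $\theta\in\ker M$ of least norm subject to $|\theta|\ge b\sqrt n$ and $\Psi(\theta)\le\gamma n$. Then $|\theta|\le e^{\gamma n/2}$, and by minimality
$$\Psi(s\theta)\ge\min(as^2|\theta|^2,\gamma n)\qquad(|s|<1).$$
Choose $D=2^mb\sqrt n$, with $m\ge0$ an integer, such that $D\le|\theta|<2D$. There are $O(n)$ possible values of $D$, all in $[1,e^{\gamma n/2}]$. The unit ball centered at $\theta$ lies in the deterministic set
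$$U_D=\Big\{y:\ |y|\le3D,\ \ \Psi(y)\le4\gamma n,\ \ \Psi(sy)\ge\tfrac12\min(as^2D^2,\gamma n)-1\text{ for }|s|<1\Big\}.$$
Let $V_D$ be the volume of $\{y\in U_D:|My|\le\sqrt n\}$.

*Upper bound on $\mathbb EV_D$.* Fix $y\in U_D$ and a row $Z$ of $M$. By (2.3) and (3.1), $\langle Z,y\rangle$ lies in any given unit interval with probability at most $C(D^{-1}+e^{-\gamma n/2})\le C/D$. Hence $\mathbb Ee^{-\langle Z,y\rangle^2}\le C/D$, and
$$\mathbb P(|My|\le\sqrt n)\le C^nD^{-(n-d)}. \tag{3.4}$$

Next let $\psi(x)=\mathbb E\sin^2(x\bar\xi/2)$ with $\xi$ admissible. For $|u|\ge\kappa/2$, the function $x\mapsto\exp(-\kappa^2\sin^2(xu/2)/(16\gamma))$ has period at most $4\pi/\kappa$ and mean at most $C\sqrt\gamma$. By (2.1) and Jensen's inequality, the integral of $e^{-\psi/\gamma}$ over any unit interval is therefore at most $C\sqrt\gamma$. Since $D/\sqrt n\ge b$,
$$\int_{\mathbb R}\exp\big(-\psi(x)/\gamma-nx^2/D^2\big)\,dx\le C\sqrt\gamma\,D/\sqrt n.$$
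Each $y\in U_D$ satisfies $\Psi_Z(y)/\gamma+n|y|^2/D^2\le13n$ for one of at most $n$ vectors $Z$. Integrating coordinate by coordinate gives $\operatorname{vol}U_D\le(C\sqrt\gamma\,D/\sqrt n)^n$. Together with (3.4) and $D^d\le e^n$, this yields
$$\mathbb EV_D\le(C\sqrt\gamma)^n\,n^{-n/2}. \tag{3.5}$$

*Lower bound on $V_D$.* The product $\prod_j(1+|Me_j|^2/n)$ has expectation at most $2^n$. So it is at most $4^n$ outside an event of probability $2^{-n}$. In that case the box
$$\{z:|z_j|\le(n+|Me_j|^2)^{-1/2}\text{ for all }j\}$$
has volume at least $n^{-n/2}$. The box lies in the unit ball, and a uniform point $z$ of it satisfies $\mathbb E_z|Mz|^2\le n/3$. Translating it by $\theta$ shows that $V_D\ge\frac23n^{-n/2}$.

By (3.5) and Markov's inequality, this happens for some $D$ with probability at most $Cn(C\sqrt\gamma)^n$. Take $\gamma$ small. ∎

Call $M$ *good for $X$* if it has full rank and (3.3) holds. This depends on $X$ only through its law. Put
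$$R=e^{\gamma n/10}.$$

**Lemma 3.2.** Fix $M$ good for $X$, and let $P$ be the orthogonal projection onto its $d$-dimensional kernel. For $s\ge1/R$, $z\in\ker M$ and any unit vector $u$,
$$\mathbb P(|PX-z|\le s)\le Cs^d,\qquad\mathbb E[\langle u,X\rangle^2;|PX-z|\le s]\le Cs^d.$$

*Proof.* We have $|\mathbb EX_je^{i\theta_jX_j}|\le|\theta_j|$ and $|\mathbb EX_j^2e^{i\theta_jX_j}|\le1$. Each summand of $\Psi_X$ is at most 1. Expanding the square therefore gives
$$|\mathbb E\langle u,X\rangle^2e^{i\langle\theta,X\rangle}|\le e^2(1+|\theta|^2)e^{-\Psi_X(\theta)}.$$
By (3.3), the integral of the right side over $\{\theta\in\ker M:|\theta|\le R\}$ is at most $C+CR^4e^{-\gamma n}\le C$. Apply (2.3) to the law of $PX$, with and without the weight $\langle u,X\rangle^2$. ∎

## 4. Delocalization on rare events

The projection argument below is related to the distance correlation lemma of [TV] and to [RV2]. We project out the atypically long columns, which is why two moments suffice.

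**Lemma 4.1.** Let $M$ be an admissible $(n-1)\times n$ matrix. Let $j\in[n]$ and $J\subset[n]\setminus\{j\}$ with $|J|=\ell\ge1$. With probability at least $1-Ce^{-c\ell}$ there is a representation
$$e_j=M^{\mathsf T}w+\sum_{i\in J}b_ie_i,\qquad|w|\le C_1,\quad|b_i|\le C_1. \tag{4.1}$$

*Proof.* First let $Z$ be an admissible vector and $\Pi$ a fixed orthogonal projection of rank $r$. By (3.1),
$$\mathbb Ee^{-|\Pi Z|^2/2}=\mathbb Ee^{i\langle\Pi g,Z\rangle}\le\mathbb Ee^{-\Psi_Z(\Pi g)}.$$
By (2.1),
$$\mathbb E\Psi_Z(\Pi g)=\tfrac12\sum_i\mathbb E\big(1-e^{-\Pi_{ii}\bar Z_i^2/2}\big)\ge cr.$$
Since $\sqrt{\Psi_Z(\Pi g)}$ is a 1-Lipschitz function of $g$, Gaussian concentration gives $\mathbb Ee^{-\Psi_Z(\Pi g)}\le Ce^{-cr}$. Markov's inequality, with a smaller $c$, now gives
$$\mathbb P(|\Pi Z|^2\le cr)\le Ce^{-cr}. \tag{4.2}$$

Let $M_1,\dots,M_n$ be the columns of $M$. Let $P$ project onto the orthogonal complement of the columns outside $J\cup\{j\}$. It has rank $\ell$. Call $i\in J$ *heavy* if $|PM_i|^2>4\ell$. Given $P$, these events are independent and each has probability at most $1/4$. By Hoeffding's inequality, at most $\ell/2$ indices are heavy, except with probability $e^{-\ell/8}$.

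Let $P'$ project onto the orthogonal complement of the heavy columns together with the columns outside $J\cup\{j\}$. It is independent of $M_j$, and on the event above its rank is at least $\ell/2$. By (4.2), $|P'M_j|^2\ge c\ell$ except with probability $Ce^{-c\ell}$.

Take $w=P'M_j/|P'M_j|^2$. Then $\langle w,M_j\rangle=1$ and $|w|\le(c\ell)^{-1/2}$. For non-heavy $i\in J$ we have $|\langle w,M_i\rangle|\le|w||PM_i|\le C$. All other columns are orthogonal to $w$. ∎

**Lemma 4.2.** Let $M$ be an admissible $(n-k)\times n$ matrix. Let the columns of the $n\times k$ matrix $W$ be an orthonormal basis of $\ker M$. Then $\mathbb E|W^{\mathsf T}e_j|^9\le C(k/n)^{9/2}$ for every $j$.

*Proof.* Suppose first that $k=1$, and let $v$ be a unit kernel vector. Then (4.1) implies $|v_j|\le C_1\sum_{i\in J}|v_i|$. For every unit vector $v$, at least half of the $\ell$-element sets $J\subset[n]\setminus\{j\}$ satisfy $\sum_{i\in J}|v_i|\le4\ell/\sqrt n$. Averaging Lemma 4.1 over $J$ gives
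$$\mathbb P(\sqrt n|v_j|>4C_1\ell)\le Ce^{-c\ell}\qquad(1\le\ell<n).$$
Since $|v_j|\le1$, it follows that $\mathbb E|v_j|^9\le Cn^{-9/2}$.

For general $k$, append $k-1$ Gaussian rows. Given $M$, the new kernel is a uniformly random line in $\ker M$. Its unit vector $v$ therefore satisfies $\mathbb E[v_j^2\mid M]=|W^{\mathsf T}e_j|^2/k$. Apply Jensen's inequality and the case $k=1$. ∎

**Proposition 4.3.** Let $A$ be an admissible $n\times n$ matrix and put $Q=\big(\frac1n\sum_j|A^{-1}e_j|^4\big)^{1/4}$. Then for all $x>0$,
$$\mathbb P(Q\ge x)\le C/x+Ce^{-cn}.$$

*Proof.* Let $r_j=|A^{-1}e_j|$. Let $d_m$ be the distance from column $m$ of $A$ to the span of the other columns. Row $m$ of $A^{-1}$ has length $1/d_m$. Put
$$\rho^2=\frac1n\sum_jr_j^2=\frac1n\sum_md_m^{-2},\qquad\rho_+=\max(\rho,1).$$

*Step 1. If $A$ satisfies the conclusion of Lemma 2.1 and $\rho\ge1$, then $d_m\le C_2/\rho$ for at least $cn$ indices $m$.*

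Fix such an $A$ and let $z=A^{-1}g$. We have $\mathbb E|z|^2=n\rho^2$ and $\mathbb E|z|^4\le3n^2\rho^4$. Hence $|z|^2\ge n\rho^2/2$ with probability at least $1/12$. Also $|Az|=|g|\le5\sqrt n$ with probability at least $24/25$. Both hold with probability at least $1/25$, and then Lemma 2.1 applies to $z$. Thus
$$\sum_m\mathbb P_g(|z_m|\ge c_1\rho/2)\ge c_1n/25.$$
Since $z_m$ has variance $d_m^{-2}$, an index with $d_m>C_2/\rho$ contributes at most $4/(c_1C_2)^2$. This is at most $c_1/50$ for large $C_2$, which proves the claim.

*Step 2. Suppose that an event $B$ is contained in each of $B_1,\dots,B_n$, where $B_m$ is determined by the columns other than $m$. Then for $u\ge1$,*
$$\mathbb P(B,\ \rho_+\ge u)\le\frac Cu\max_m\mathbb P(B_m)+Ce^{-cn}. \tag{4.3}$$

This refines the "invertibility via distance" argument of [R, RV1]. It is trivial for $u=1$. For $u>1$, Step 1 bounds the left side by
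$$\frac Cn\sum_m\mathbb P(B_m,\ d_m\le C_2/u)+Ce^{-cn}.$$
Condition on the columns other than $m$, and apply Lemmas 3.1 and 3.2 with $d=1$.

*Step 3.* Fix $j$ and $J$ as in Lemma 4.1, and let
$$B=\Big\{r_j>C_1\Big(1+\sum_{i\in J}r_i\Big)\Big\}.$$
Let $B_m$ be the event that (4.1) fails for the matrix whose rows are the columns of $A$ other than $m$. Outside $B_m$ we have $e_j=A\tilde w+\sum_{i\in J}b_ie_i$ with $|\tilde w|,|b_i|\le C_1$. Applying $A^{-1}$ shows that $B$ fails. So $B\subset B_m$ for every $m$, and (4.3) applies with $\mathbb P(B_m)\le Ce^{-c\ell}$.

For every $A$, at least half of the $\ell$-element sets $J$ satisfy $\sum_{i\in J}r_i\le4\ell\rho$. Averaging over $J$ gives
$$\mathbb P(r_j>5C_1\ell\rho_+,\ \rho_+\ge u)\le Ce^{-c\ell}/u+Ce^{-cn}\qquad(1\le\ell<n).$$
Taking $B$ to be the whole space in (4.3) gives $\mathbb P(\rho_+\ge u)\le C/u+Ce^{-cn}$. Since $r_j\le\sqrt n\rho_+$, we may sum these tail bounds over $\ell<n$ and average over $j$ to get
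$$\mathbb E[(Q/\rho_+)^4;\rho_+\ge u]\le C/u+Ce^{-cn}.$$
Finally, for $x\ge1$, decomposing dyadically in $\rho_+$ gives
$$\mathbb P(Q\ge x)\le\mathbb P(\rho_+\ge x)+\frac{16}{x^4}\sum_{u\in\{1,2,4,\dots\},\ u\le x}u^4\,\mathbb E[(Q/\rho_+)^4;\rho_+\ge u]\le\frac Cx+Ce^{-cn}.$$
The case $x<1$ is trivial. ∎

Since $Q\ge\rho\ge\|A^{-1}\|/\sqrt n$, we recover the known bound
$$p_A(\varepsilon)\le C\varepsilon+Ce^{-cn}. \tag{4.4}$$

## 5. Reduction to a small matrix

Let $0<h\le1/4$ and $k=\lceil h^{-6}\rceil<n$. Let $I\subset[n]$ be a uniformly random $k$-element set, independent of $A$.

Let the columns of $W_I$ be an orthonormal basis of the kernel of the rows outside $I$, chosen as a function of those rows. Let $A_I$ consist of the rows in $I$. Put
$$Y_I=A_IW_I,\qquad q_A(\varepsilon)=\mathbb P\big(s_k(Y_I)\le\varepsilon k^{-1/2}\big).$$

**Lemma 5.1.** For all $\varepsilon>0$,
$$q_A((1-h)\varepsilon)-Ch\varepsilon-Ce^{-cn}\le p_A(\varepsilon)\le q_A((1+h)\varepsilon)+Ch\varepsilon+Ce^{-cn}. \tag{5.1}$$
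Moreover,
$$|p_{G_k}(\varepsilon)-F(\varepsilon)|\le Ch\varepsilon. \tag{5.2}$$

*Proof.* Let $x_i=A^{-1}e_i$, and put
$$S=\frac1n\sum_{i=1}^nx_ix_i^{\mathsf T},\qquad S_I=\frac1k\sum_{i\in I}x_ix_i^{\mathsf T}.$$
The matrix with columns $x_i$, $i\in I$, equals $W_IY_I^{-1}$. So the eigenvalues of $S$ are $(\sqrt n\,s_i(A))^{-2}$, and the nonzero eigenvalues of $S_I$ are $(\sqrt k\,s_i(Y_I))^{-2}$.

The variance formula for sampling without replacement gives $\mathbb E_I\|S_I-S\|_{\rm HS}^2\le Q^4/k$. By Chebyshev's inequality and Proposition 4.3,
$$\mathbb P(\|S_I-S\|>h\varepsilon^{-2})\le\mathbb E\min\big(1,(h\varepsilon Q)^4\big)\le Ch\varepsilon+Ce^{-cn}. \tag{5.3}$$
Since $1-h\ge(1+h)^{-2}$ and $(1-h)^{-2}\ge1+h$, this proves (5.1).

If $A=G_n$, then $Y_I$ has the law of $G_k$. Let $n\to\infty$ in (5.1) with $h$ fixed. Edelman's limit and the Lipschitz property of $F$ give (5.2). ∎

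## 6. A local limit theorem

Let $X\in\mathbb R^n$ be admissible, let $v_1,\dots,v_k$ be orthonormal, and put $y=(\langle X,v_i\rangle)_{i\le k}$. Then $y=\sum_jX_jw_j$, where the vectors $w_j\in\mathbb R^k$ satisfy $\sum_jw_jw_j^{\mathsf T}=\mathrm{Id}$. Define
$$\Lambda=\frac1n\sum_j\big(1+n^{3/2}|w_j|^3\big)\delta_n(X_j).$$

Suppose that the derivatives of $f:\mathbb R^k\to\mathbb C$ of orders $m=2,3$ along any unit direction are bounded by $K\Theta^m$, where $\Theta\ge1$. Then
$$|\mathbb Ef(y)-\mathbb Ef(g)|\le CK\Theta^3\Lambda. \tag{6.1}$$
This is Lindeberg's argument. Replace the $X_j$ one at a time by standard Gaussians. The Taylor terms of order at most two cancel. The remainder for an increment $\xi w_j$ is at most
$$CK\Theta^3\min(|\xi w_j|^2,|\xi w_j|^3)\le\frac{CK\Theta^3}n\big(1+n^{3/2}|w_j|^3\big)\,\xi^2\min\Big(1,\frac{|\xi|}{\sqrt n}\Big).$$
For a Gaussian $\xi$ we have $\delta_n(\xi)\le2/\sqrt n\le C\delta_n(X_j)$ by (2.2). This proves (6.1).

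For $x\in\mathbb R^k$, $k\ge2$, write $x=(x_1,x')$.

**Lemma 6.1.** Suppose that $v_1$ spans the kernel of an $(n-1)\times n$ matrix that is good for $X$. Let $t\ge R^{-1/2}$ and $\lambda_2,\dots,\lambda_k\ge0$, and put
$$H(x')=\Big(t^2+\sum_{i\ge2}\lambda_i^2x_i^2\Big)^{1/2},\qquad\tau=\Big(t^2+\sum_{i\ge2}\lambda_i^2\Big)^{1/2}.$$
If $0<\beta\le1/2$ and $k\beta^{-3}\le\sqrt n$, then
$$\big|\mathbb P(|y_1|\le H(y'))-\mathbb P(|g_1|\le H(g'))\big|\le C\tau\big(\beta+k^2\beta^{-7}\Lambda\big).$$

*Proof.* Let $z$ denote either $y$ or $g$. In both cases, for $s\ge\tau$ and $i\ge2$,
$$\sup_u\mathbb P(|z_1-u|\le s)\le Cs,\qquad\mathbb E[z_i^2;|z_1|\le s]\le Cs, \tag{6.2}$$
and for $|\omega_1|\le R$,
$$|\mathbb Ee^{i\langle\omega,z\rangle}|\le\exp\big(|\omega'|^2-\tfrac12\min(a\omega_1^2,\gamma n)\big). \tag{6.3}$$
For $y$ these follow from Lemma 3.2 and (3.1)–(3.3). For $g$ they are immediate.

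*Truncation.* Let $\mathcal D=\{x:|x_1|\le H(x')\}$. For $r\in\{-1,0,1\}$ let
$$\mathcal D_r=\Big\{x:\ |x_1|\le\min(H(x'),\tau/\beta)+2r\beta\tau,\ \ |x'|\le(\beta^{-1}+r)\sqrt k\Big\}.$$
Then $\mathcal D_0\subset\mathcal D$. By (6.2) and Markov's inequality, for $s\ge\tau$,
$$\mathbb P(|z_1|\le2s,\ H(z')\ge s)\le C\tau^2/s,\qquad\mathbb P(|z_1|\le\tau/\beta,\ |z'|>\sqrt k/\beta)\le C\tau\beta.$$
Summing the first bound over $s=2^m\tau/\beta$, $m\ge0$, gives $\mathbb P(z\in\mathcal D\setminus\mathcal D_0)\le C\tau\beta$.

*Smoothing.* Let $\eta\in\mathbb R^k$ be independent of $z$, with i.i.d. coordinates of density proportional to $(\sin(x/6)/x)^6$. Each coordinate has a finite fourth moment, and its characteristic function $\chi$ is supported in $[-1,1]$. Put $\nu=\beta^{3/2}$ and $N=\nu(\tau\eta_1,\eta')$.

By Markov's inequality for fourth moments, outside an event of probability $C(\nu/\beta)^4=C\beta^2$ we have
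$$|N_1|\le\beta\tau,\qquad\Big(\sum_{i\ge2}\lambda_i^2N_i^2\Big)^{1/2}\le\beta\tau,\qquad|N'|\le\sqrt k.$$
For such $N$, both $\mathcal D_0+N\subset\mathcal D_1$ and $\mathcal D_{-1}-N\subset\mathcal D_0$. By (6.2), $z$ lies in any given translate of $\mathcal D_r$ with probability at most $C\tau/\beta$. So the exceptional values of $N$ cost at most $C\tau\beta$, and
$$\mathbb P(z+N\in\mathcal D_{-1})-C\tau\beta\le\mathbb P(z\in\mathcal D)\le\mathbb P(z+N\in\mathcal D_1)+C\tau\beta.$$
The variable $g_1+N_1$ has density at most 1 and is independent of $g'+N'$. Also $\mathbb E|g'+N'|^2\le Ck$. Hence
$$\mathbb P(g+N\in\mathcal D_1\setminus\mathcal D_{-1})\le C\beta\tau+C(\tau/\beta)\beta^2\le C\tau\beta.$$
It therefore suffices to compare $\mathbb P(y+N\in\mathcal D_r)$ with $\mathbb P(g+N\in\mathcal D_r)$ for $r=\pm1$.

By Fourier inversion,
$$\mathbb P(z+N\in\mathcal D_r)=\frac1{(2\pi)^k}\int\widehat{\mathbf 1}_{\mathcal D_r}(\omega)\,\chi(\nu\tau\omega_1)\prod_{i\ge2}\chi(\nu\omega_i)\ \mathbb Ee^{i\langle\omega,z\rangle}\,d\omega.$$
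Put $L=\sqrt k/\nu$, so that $L^2=k\beta^{-3}\le\sqrt n$. The integrand vanishes unless $|\omega_1|\le1/(\nu\tau)\le R$ and $\omega'\in[-1/\nu,1/\nu]^{k-1}$. In particular $|\omega'|\le L$. Split the integral at $|\omega_1|=\Theta:=C_3L$, where $C_3\ge1$ is chosen next.

*High frequencies.* We have $|\widehat{\mathbf 1}_{\mathcal D_r}|\le\operatorname{vol}\mathcal D_r\le\tau(C/\beta)^k$, and $(C/(\beta\nu))^k\le e^{CL^2}$. By (6.3), the region $|\omega_1|>\Theta$ contributes at most
$$\tau e^{CL^2}\Big(\int_{|\theta|>\Theta}e^{-a\theta^2/2}\,d\theta+2Re^{-\gamma n/2}\Big)\le C\tau e^{-L^2}\le C\tau\beta,$$
provided $C_3$ is large enough.

*Low frequencies.* Inverting in $\omega'$, the region $|\omega_1|\le\Theta$ contributes $\mathbb Ef(z)$, where
$$f(x)=\frac1{2\pi}\int_{-\Theta}^\Theta e^{i\theta x_1}\chi(\nu\tau\theta)\ \mathbb E\Big[\int_{\mathbb R}e^{-i\theta u}\mathbf 1_{\mathcal D_r}(u,x'+N')\,du\Big]d\theta.$$
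Thus $\|f\|_\infty\le C\Theta\tau/\beta$. The Fourier transform of $f$ is supported in the ball of radius $2\Theta$. By Bernstein's inequality for band-limited functions, the $m$-th derivative of $f$ along any unit direction is at most $(2\Theta)^m\|f\|_\infty$. Now (6.1) gives
$$|\mathbb Ef(y)-\mathbb Ef(g)|\le C\Theta^4\tau\beta^{-1}\Lambda\le C\tau k^2\beta^{-7}\Lambda.\qquad∎$$

## 7. Proof of Theorem 1

Write $\delta=\delta(A)$ and set
$$h=\delta^{1/93},\qquad k=\lceil h^{-6}\rceil,\qquad\beta=h^9.$$
If $h>1/4$, the theorem follows from (4.4). So assume $h\le1/4$. By (2.2), $k\beta^{-3}\le2h^{-33}\le\sqrt n$ for large $n$.

Let $\varepsilon\ge R^{-1/3}$ and put $t_0=\varepsilon/\sqrt k\ge R^{-1/2}$. Let $t$ be uniform on $[t_0,(1+h)t_0]$ and independent of everything else.

Fix $I$. Replace the rows of $A$ indexed by $I$, one at a time, by independent Gaussian rows. This leaves $W_I$ unchanged and turns $Y_I$ into a copy of $G_k$. We estimate the change in $\mathbb P(s_k(Y)\le t)$ at one step, where $Y$ is the current $k\times k$ matrix.

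**The secular equation.** Let $X$ be the row being replaced, with index $i\in I$. Let $M$ be the admissible matrix formed by the other $n-1$ current rows. Let $B$ be the $(k-1)\times k$ matrix formed by the other rows of $Y$.

Choose an orthonormal basis $u_1,\dots,u_k$ in which $B^{\mathsf T}B=\operatorname{diag}(0,\sigma_2^2,\dots,\sigma_k^2)$, and let $\sigma_*=\min_l\sigma_l>0$. Put $v_l=W_Iu_l$ and $y_l=\langle X,v_l\rangle$. Then $v_1$ spans $\ker M$, and in this basis
$$Y^{\mathsf T}Y=\operatorname{diag}(0,\sigma_2^2,\dots,\sigma_k^2)+yy^{\mathsf T}.$$
By interlacing, $s_k(Y)\le\sigma_*\le s_{k-1}(Y)$. If $t\ge\sigma_*$, the event $s_k(Y)\le t$ holds whatever $X$ is, and the replacement changes nothing. If $t<\sigma_*$, the event is equivalent to $\det(Y^{\mathsf T}Y-t^2\,\mathrm{Id})\le0$, that is, to
$$y_1^2\le t^2+\sum_{l\ge2}\frac{t^2}{\sigma_l^2-t^2}\,y_l^2.$$
This is the event in Lemma 6.1, with
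$$\tau^2\le t^2\Big(1+\sum_{l\ge2}\sigma_l^{-2}\Big)(1-t/\sigma_*)^{-1}. \tag{7.1}$$

**The size of $\tau$.** Computing the trace of $(BB^{\mathsf T})^{-1}$ gives $\sum_l\sigma_l^{-2}=\sum_md_m^{-2}$, where $d_m$ is the distance from row $m$ of $B$ to the span of its other rows. Equivalently, $d_m$ is the length of the projection of the corresponding row of $M$ onto the two-dimensional kernel of the other $n-2$ rows of $M$.

By Lemmas 3.1 and 3.2 with $d=2$, we have $\mathbb P(d_m\le s)\le Cs^2+Ce^{-cn}$. So for a suitable $c_2>0$,
$$\mathbb P(d_m\le s)\le Cs^2\qquad\text{for }s\ge e^{-c_2n}.$$
Let $\mathcal G$ be the event that $M$ is good for $X$ and all $d_m\ge e^{-c_2n}$. It is determined by $M$, and $\mathbb P(\mathcal G^c)\le Ce^{-cn}$. Moreover,
$$\mathbb E\Big[\Big(1+\sum_l\sigma_l^{-2}\Big)^{3/4};\mathcal G\Big]\le1+\sum_m\mathbb E[d_m^{-3/2};\mathcal G]\le Ck.$$
For every value of $\sigma_*$ we also have
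$$\mathbb E_t\big[(1-t/\sigma_*)^{-3/4};t<\sigma_*\big]\le Ch^{-3/4}.$$
Indeed, if $\sigma_*\ge4t_0$ the integrand is at most 2. Otherwise the average is at most $(4t_0)^{3/4}\cdot4(ht_0)^{1/4}/(ht_0)$. With (7.1), these bounds give
$$\big(\mathbb E[\tau^{3/2};\mathcal G,\ t<\sigma_*]\big)^{2/3}\le Ct_0k^{2/3}h^{-1/2}. \tag{7.2}$$

**One replacement.** The vectors $w_j$ of Section 6 satisfy $|w_j|=|W_I^{\mathsf T}e_j|$. Lemma 4.2 and Minkowski's inequality give
$$(\mathbb E\Lambda^3)^{1/3}\le Ck^{3/2}\Delta_i,\qquad\text{where }\Delta_i=\frac1n\sum_j\delta_n(A_{ij}). \tag{7.3}$$
On $\mathcal G\cap\{t<\sigma_*\}$, apply Lemma 6.1 conditionally on $M$ and $t$. By Hölder's inequality, (7.2) and (7.3), this replacement changes $\mathbb P(s_k(Y)\le t)$ by at most
$$Ct_0k^{2/3}h^{-1/2}\big(\beta+k^{7/2}\beta^{-7}\Delta_i\big)+Ce^{-cn}.$$

**Conclusion.** Sum over $i\in I$ and average over $I$, using $\mathbb E_I\sum_{i\in I}\Delta_i=k\delta$. We get
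$$\big|\mathbb E_t\big[q_A(\sqrt k\,t)-p_{G_k}(\sqrt k\,t)\big]\big|\le C\varepsilon k^{7/6}h^{-1/2}\big(\beta+k^{7/2}\beta^{-7}\delta\big)+Ce^{-cn}.$$
Here $k^{7/6}h^{-1/2}\le Ch^{-15/2}$ and $k^{7/2}\beta^{-7}\delta\le Ch^{-21-63+93}=Ch^9$. So the right side is at most $Ch\varepsilon+Ce^{-cn}$.

The function $q_A$ is nondecreasing and $\sqrt k\,t\in[\varepsilon,(1+h)\varepsilon]$. Using (5.2) and the Lipschitz property of $F$, we obtain
$$q_A(\varepsilon)\le F(\varepsilon)+Ch\varepsilon+Ce^{-cn},\qquad q_A((1+h)\varepsilon)\ge F(\varepsilon)-Ch\varepsilon-Ce^{-cn}$$
for all $\varepsilon\ge R^{-1/3}$. Together with (5.1), this gives
$$|p_A(\varepsilon)-F(\varepsilon)|\le Ch\varepsilon+Ce^{-cn} \tag{7.4}$$
for $\varepsilon\ge4R^{-1/3}$. For smaller $\varepsilon$, both $p_A(\varepsilon)$ and $F(\varepsilon)$ are at most $Ce^{-cn}$, by (4.4). So (7.4) holds for all $\varepsilon\ge0$.

Finally let $\varepsilon_1=\sqrt{2\log(1/h)}\ge1$. For $\varepsilon\ge\varepsilon_1$ we have $1-F(\varepsilon)\le h$, and by (7.4),
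$$1-p_A(\varepsilon)\le1-p_A(\varepsilon_1)\le Ch\varepsilon_1+Ce^{-cn}.$$
Hence, for all $\varepsilon\ge0$,
$$|p_A(\varepsilon)-F(\varepsilon)|\le Ch\varepsilon_1\min(\varepsilon,1)+Ce^{-cn}.$$
Since $h\varepsilon_1\le C\delta^{1/100}$, the theorem follows. ∎

## 8. Proofs of Theorem 3 and Proposition 4

**Proof of Theorem 3.** For Gaussian matrices the limit exists and takes values in $(0,\infty)^m$ [RR].

Fix $h\le1/4$ with $k=\lceil h^{-6}\rceil\ge m$. Given $I$ and the rows outside $I$, the rows of $Y_I$ are independent. Apply (6.1) to each of them with $f(x)=e^{i\langle\omega,x\rangle}$. By (7.3), the characteristic functions of $Y_I$ and $G_k$ differ at each fixed point by $O(\delta(A_n))$. So $Y_I$ converges in distribution to $G_k$ as $n\to\infty$.

By Weyl's inequality and (5.3) with $\varepsilon=1$, outside an event of probability $Ch+o(1)$,
$$\max_{0\le l<m}\Big|\big(\sqrt n\,s_{n-l}(A_n)\big)^{-2}-\big(\sqrt k\,s_{k-l}(Y_I)\big)^{-2}\Big|\le h.$$
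Let $n\to\infty$ and then $h\to0$, and apply the continuous mapping theorem. ∎

**Proof of Proposition 4.** Let $\zeta_1,\zeta_2,\dots$ be independent, where $\zeta_m=\pm\pi_m^{-1/2}$ with probability $\pi_m/2$ each and $\zeta_m=0$ otherwise. Put
$$\xi=\sum_{m\ge1}2^{-m/2}\zeta_m,\qquad\xi_m=\sum_{l\le m}2^{-l/2}\zeta_l.$$
Then $\xi$ has mean zero and variance one, and $\xi_m$ has variance $1-2^{-m}$. We choose the numbers $\pi_m\in(0,1]$ inductively, starting from $\pi_1=1$.

Suppose $\pi_1,\dots,\pi_m$ are chosen. Since $F'(0)=1$, there is $\varepsilon_m\in(0,1)$ with
$$F\big(\varepsilon_m(1-2^{-m})^{-1/2}\big)>(1+2^{-m-1})\varepsilon_m.$$
Apply Corollary 2 to $\xi_m$, rescaled to variance one. We can then choose $n_m\ge\max(m,1/\varepsilon_m)$ such that $r_{n_m}\le2^{-m-2}$ and the $n_m\times n_m$ matrix $A'$ with i.i.d. entries $\xi_m$ satisfies $p_{A'}(\varepsilon_m)\ge(1+2^{-m-1})\varepsilon_m$. Require all later choices to satisfy
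$$\pi_l\le2^{-l-2}\varepsilon_m/n_m^2\qquad(l>m).$$
Each $\pi_l$ is subject to only finitely many such conditions.

Under the natural coupling, the $n_m\times n_m$ matrix $A$ with entries $\xi$ differs from $A'$ with probability at most $2^{-m-2}\varepsilon_m$. Hence $p_A(\varepsilon_m)\ge(1+2^{-m-2})\varepsilon_m\ge(1+r_{n_m})\varepsilon_m$. ∎

## References

[E] A. Edelman, *Eigenvalues and condition numbers of random matrices*, SIAM J. Matrix Anal. Appl. 9 (1988), 543–560.

[Es] C. G. Esseen, *On the concentration function of a sum of independent random variables*, Z. Wahrsch. Verw. Gebiete 9 (1968), 290–308.

[G] S. Gong, *The Spielman–Teng bound with the optimal exponential rate*, arXiv:2612.05941.

[H] C. E. Häggblom, *Ultra-hard-edge universality under deterministic preconditioning*, arXiv:2610.31143.

[HC] H. He, G. Cheng, *The smallest singular value of a random sign matrix: the Spielman–Teng conjecture*, arXiv:2611.32090.

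[L] G. V. Livshyts, *The smallest singular value of heavy-tailed not necessarily i.i.d. random matrices via random rounding*, J. Anal. Math. 145 (2021), 257–306.

[LTV] G. V. Livshyts, K. Tikhomirov, R. Vershynin, *The smallest singular value of inhomogeneous square random matrices*, Ann. Probab. 49 (2021), 1286–1309; arXiv:1909.04219.

[R] M. Rudelson, *Invertibility of random matrices: norm of the inverse*, Ann. of Math. 168 (2008), 575–600.

[RR] J. A. Ramírez, B. Rider, *Diffusion at the random matrix hard edge*, Comm. Math. Phys. 288 (2009), 887–906.

[RT] E. Rebrova, K. Tikhomirov, *Coverings of random ellipsoids, and invertibility of matrices with i.i.d. heavy-tailed entries*, Israel J. Math. 227 (2018), 507–544.

[RV1] M. Rudelson, R. Vershynin, *The Littlewood–Offord problem and invertibility of random matrices*, Adv. Math. 218 (2008), 600–633.

[RV2] M. Rudelson, R. Vershynin, *Delocalization of eigenvectors of random matrices with independent entries*, Duke Math. J. 164 (2015), 2507–2538.

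[SSS] A. Sah, J. Sahasrabudhe, M. Sawhney, *On the Spielman–Teng conjecture*, arXiv:2405.20308.

[T] K. Tikhomirov, *Singularity of random Bernoulli matrices*, Ann. of Math. 191 (2020), 593–634.

[TV] T. Tao, V. Vu, *Random matrices: the distribution of the smallest singular values*, Geom. Funct. Anal. 20 (2010), 260–297.

[W] H. Wang, *Optimal smoothed analysis and quantitative universality for the smallest singular value of random matrices*, arXiv:2211.03975.
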